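\documentclass{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal Hardy--Lieb--Thirring constants]{Optimal constants in Hardy--Lieb--Thirring inequalities and the operator $-d^2/dr^2-1/(4r^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal constant in the Hardy--Lieb--Thirring inequality on $\R^d$, $d\ge3$, for eigenvalue moments of order $\gamma\le c\,d/\log d$. It equals the constant for a single eigenvalue. In high dimensions this equality ends at $\gamma\sim\frac12\log(j_1/j_0)\,d/\log d$, where $j_\nu$ is the first positive zero of the Bessel function $J_\nu$. We also find the optimal constants in all the endpoint inequalities of Ekholm and Frank on the half-line. In the plane we prove the Lieb--Thirring conjecture for radial potentials when $\gamma$ is small, and for arbitrary potentials up to a factor that tends to $1$ as $\gamma\to0$.
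\end{abstract}

\maketitle

\section{Introduction}

\subsection{Eigenvalue sums and a critical potential}

The Lieb--Thirring inequality \cite{LT} bounds the moments of the negative eigenvalues of a Schr\"odinger operator by an integral of the potential $V\ge0$:
\[
\Tr(-\Delta-V)_-^\gamma\le L_{\gamma,d}\int_{\R^d}V^{\gamma+d/2}\,dx .
\]
Ekholm and Frank discovered that such a bound survives when the full Hardy weight is subtracted from the Laplacian. Consider the Friedrichs realizations of
\[
H_d:=-\Delta-\frac{(d-2)^2}{4|x|^2}\quad\text{over }\R^d,\ d\ge2,
\qquad
H_1:=-\frac{d^2}{dr^2}-\frac1{4r^2}\quad\text{over }(0,\infty).
\]

\begin{theorem}[Cf.\ \cite{EF1,EF2,LT}]\label{thm-known}
The following inequalities hold with finite constants.
\begin{enumerate}[(1)]
\item For $d\ge2$ and $\gamma>0$,
\[
\Tr(H_d-V)_-^\gamma\le C_{\gamma,d}\int_{\R^d}V^{\gamma+d/2}\,dx .
\]
\item For $0\le\alpha<1$,
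\[
\Tr(H_1-V)_-^{(1-\alpha)/2}\le C_\alpha\int_0^\infty V(r)\,r^\alpha\,dr .
\]
\end{enumerate}
\end{theorem}

From now on $L_{\gamma,d}$, $C_{\gamma,d}$ and $C_\alpha$ denote the optimal constants. A superscript $(1)$ marks the optimal constant when only the lowest eigenvalue is kept on the left. The problem we address is to find $C_{\gamma,d}$ and $C_\alpha$.

Theorem \ref{thm-known} has since been extended to fractional operators \cite{FLS2}, reproved \cite{F1}, and complemented by bounds on the number of eigenvalues \cite{DFLNN}. Optimizers for a fixed number of eigenvalues are studied in \cite{CGW}. To our knowledge, however, $C_{\gamma,d}$ has not been determined for any $d\ge3$ and any $\gamma$, nor $C_\alpha$ for any $\alpha$. For instance, \cite{EF2} gives $0.533\le C_0\le1.185$.

When $d=2$ the Hardy term vanishes and $C_{\gamma,2}=L_{\gamma,2}$. This constant is known for $\gamma\ge3/2$ \cite{LW}. For small $\gamma$, Lieb and Thirring conjectured that it equals $L^{(1)}_{\gamma,2}$; that equality is false for $\gamma>1$ \cite{FGL}. See \cite{F2} for a survey.

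\subsection{The logarithm at the origin}

The radial part of every $H_d$ is unitarily equivalent to $H_1$. This operator was analyzed by Kirsten, Loya and Park \cite{KLP}. Its solutions at energy zero are $r^{1/2}(c_1+c_2\log r)$, and a self-adjoint boundary condition at the origin selects one of them. The boundary parameter then enters the eigenvalue equation as a shift of the \emph{logarithm} of the spectral parameter. It creates exactly one negative eigenvalue when the selected solution has a zero in the interval \cite[Sec.\ 5]{KLP}.

In \cite{KLP} this logarithm produces a branch point of the zeta function. A similar logarithm appears in the study of eigenvalue sums. Seen from outside, a potential near the origin is one of these boundary conditions. A very weak potential can create the zero by acting over a long range of $\log r$, and for small $\gamma/d$ this is by far the cheapest way to obtain an eigenvalue. We cut an arbitrary potential into pieces that create one zero each, and show that every piece pays for its own eigenvalue.

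\subsection{The optimal constant in dimensions $d\ge3$}

Put
\[
p:=\gamma+\frac d2,\qquad p':=\frac p{p-1},\qquad \theta:=\frac{2\gamma}p,
\]
and define
\begin{equation}\label{defS}
S(\theta,s):=\sup_{f\ne0}\frac{\|e^{\theta t}f^2\|_{L^s(\R)}}{\int_\R\big(f'^2+e^{2t}f^2\big)\,dt},
\qquad S:=S(\theta,p').
\end{equation}
Let $j_0=2.404\ldots$ and $j_1=3.831\ldots$ be the first positive zeros of $J_0$ and $J_1$.

\begin{theorem}\label{thm-main}
There are absolute constants $c_1,c_2>0$ such that the following properties hold for all $d\ge3$.
\begin{enumerate}[(1)]
\item If $0<\gamma\le c_1d/\log d$, then
\[
C_{\gamma,d}=C^{(1)}_{\gamma,d}=\frac{S^p}{|\Sph|},
\]
and this constant is attained by a radial potential.
\item If $\gamma\ge c_2d/\log d$, then $C_{\gamma,d}>C^{(1)}_{\gamma,d}$.
\item Let $\kappa:=\frac12\log(j_1/j_0)=0.2329\ldots$ and $\eps>0$. For all sufficiently large $d$, assertions (1) and (2) hold with $c_1=\kappa-\eps$ and $c_2=\kappa+\eps$.
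\end{enumerate}
\end{theorem}

\begin{remark}
Assertion (1) covers every fixed $\gamma$ in high dimensions. For $\gamma=1$ the usual duality turns it into the following statement. If $d$ is large, then for all $N$ and all orthonormal $u_1,\dots,u_N$,
\[
\sum_{n=1}^N\langle u_n,H_du_n\rangle\ge K_d\int_{\R^d}\Big(\sum_{n=1}^N|u_n|^2\Big)^{1+2/d}dx,
\]
where $K_d$ is the optimal constant for $N=1$. With $-\Delta$ in place of $H_d$ this is false in every dimension $d\ge3$; see \cite{FGL}.
\end{remark}

\subsection{The half-line and the plane}

On the half-line the constants can be written down in terms of modified Bessel functions.

\begin{theorem}\label{thm-half}
For every $0\le\alpha<1$, we have
\[
C_\alpha=\sup_{x>0}\,x^{1-\alpha}I_0(x)K_0(x).
\]
In particular, $C_0=0.533\ldots$.
\end{theorem}

Our last result concerns the Lieb--Thirring conjecture in the plane.

\begin{theorem}\label{thm-plane}
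There is $\gamma_0>0$ such that the following holds for $0<\gamma\le\gamma_0$.
\begin{enumerate}[(1)]
\item For every radial $V\ge0$ on $\R^2$,
\[
\Tr(-\Delta-V)_-^\gamma\le L^{(1)}_{\gamma,2}\int_{\R^2}V^{1+\gamma}\,dx .
\]
\item Both $L_{\gamma,2}$ and $L^{(1)}_{\gamma,2}$ are of the form
\[
\frac1{4\pi e\gamma}\Big(1+\mathcal O\big(\gamma\log(1/\gamma)\big)\Big).
\]
In particular, $L_{\gamma,2}/L^{(1)}_{\gamma,2}\to1$ as $\gamma\to0$.
\end{enumerate}
\end{theorem}

For comparison, the argument of \cite{LT} loses a factor $4e$ as $\gamma\to0$.

\begin{remark}
We have not computed $c_1$, so we make no claim about the case $d=3$, $\gamma=1$. We do not find the value of $C_{\gamma,d}$ above the transition. For nonradial potentials in the plane, we prove the Lieb--Thirring conjecture only in the asymptotic sense just stated.
\end{remark}

The article is arranged as follows. Section \ref{sec-one} studies the constant for one eigenvalue. Section \ref{sec-cell} contains the main estimate, which concerns one piece of a potential. In Section \ref{sec-radial} we add up the pieces and prove Theorem \ref{thm-plane} (1). Sections \ref{sec-general} and \ref{sec-second} complete the proof of Theorem \ref{thm-main}. Theorems \ref{thm-half} and \ref{thm-plane} (2) are proved in Sections \ref{sec-half} and \ref{sec-plane}. They use explicit resolvent kernels together with a trace bound, given in Appendix \ref{sec-appendix}, that extends an argument of Hundertmark, Lieb and Thomas \cite{HLT}.

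\section{The constant for one eigenvalue}\label{sec-one}

The letter $C$ without indices denotes absolute constants, which may change from line to line. Test functions are real. Eigenvalues are defined by the min-max principle over smooth functions with compact support away from the origin. By monotone convergence, it therefore suffices to prove upper bounds for potentials that have such a support and take values in $\{0\}\cup[1/n,n]$ for some $n$.

Let $d\ge2$. Write $x=e^t\omega$ with $\omega\in\Sph$, and let $d\omega$ be the invariant probability measure on the sphere. Put
\[
\psi(x)=|x|^{-(d-2)/2}f(t,\omega),\qquad V(x)=|x|^{-2}w(t,\omega).
\]
After division by $|\Sph|$, the quantities $\langle\psi,(H_d-V)\psi\rangle$, $\|\psi\|^2$ and $\int V^p$ become
\begin{equation}\label{cyl}
\iint\big(f_t^2+|\nabla_\omega f|^2-wf^2\big),\qquad \iint e^{2t}f^2,\qquad \iint w^pe^{-2\gamma t},
\end{equation}
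where the integrals are with respect to $dt\,d\omega$. For functions of $t$ alone and an interval $J$, we write
\[
h_J[f]:=\int_J\big(f'^2+e^{2t}f^2\big)dt,\qquad Q_J[f]:=\int_J\big(f'^2-wf^2\big)dt .
\]
The eigenvalues of $Q_J$ always refer to the space $L^2(J,e^{2t}dt)$, with Neumann conditions at finite endpoints.

If $J=(-\infty,T)$ with $1\le T\le\infty$, then
\begin{equation}\label{point}
f(t)^2\le C\,h_J[f]\cdot\begin{cases}e^{-t}&0\le t<T,\\ 1+|t|&t\le0.\end{cases}
\end{equation}
The first bound is the Sobolev inequality on $[t-e^{-t},t]$. The second follows from the first and from $|f(t)-f(0)|^2\le|t|\int f'^2$.

\begin{lemma}\label{lem-one}
We have $C^{(1)}_{\gamma,d}=S^p/|\Sph|$. The supremum defining $S$ is attained at a positive nonincreasing function $f$, which satisfies
\begin{equation}\label{EL}
-f''+e^{2t}f=wf,\qquad w=Ae^{\beta t}f^{2/(p-1)},\qquad\beta:=\theta p'\le2,
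\end{equation}
with a constant $A>0$. The potential $V=|x|^{-2}w$ attains $C^{(1)}_{\gamma,d}$.
\end{lemma}

\begin{proof}
By scaling and H\"older's inequality, $(C^{(1)}_{\gamma,d})^{1/p}$ is the supremum of the quotient $\|\psi\|_{2p'}^2/\langle\psi,(H_d+1)\psi\rangle$. Symmetric decreasing rearrangement does not lower this quotient. For radial $\psi$ it equals $|\Sph|^{-1/p}$ times the quotient in \eqref{defS}. Since compactly supported functions are dense for the norm $h_\R^{1/2}$, the first assertion follows.

The numerator in \eqref{defS} is a power of $\int e^{\beta t}|f|^{2p'}dt$. By \eqref{point}, the tails of this integral are uniformly small on the set $\{h_\R\le1\}$. For the right tail we use
\[
\int_b^\infty e^{\beta t}|f|^{2p'}dt\le\sup_{t\ge b}|f(t)|^{2p'-2},\qquad b\ge0.
\]
Hence a maximizer exists. Now regard $f(\log|x|)$ as a radial function on $\R^2$. Then $h_\R$ is a multiple of its squared $H^1$ norm, and the weight $|x|^{\beta-2}$ is nonincreasing. By rearrangement in $\R^2$, the maximizer can be taken nonnegative and nonincreasing.

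Its Euler--Lagrange equation is \eqref{EL}, so it is positive. Finally,
\[
h_\R[f]=\int wf^2=\|e^{-\theta t}w\|_p\,\|e^{\theta t}f^2\|_{p'}=\|e^{-\theta t}w\|_p\,S\,h_\R[f].
\]
Thus $S^p\int w^pe^{-2\gamma t}dt=1$, while $-1$ is an eigenvalue.
\end{proof}

When $\theta$ is small, the term $e^{2t}$ acts on the scale $y=\theta t$ as a Dirichlet condition at $y=0$. This leads to two model constants. Let $\mathcal B$ be the set of functions $F$ on $(-\infty,0]$ with $F(0)=0$ and $\int F'^2\le1$. For $1\le s\le\infty$, put
\[
\sigma_D(s):=\sup_{F\in\mathcal B}\|e^yF^2\|_s,\qquad
\sigma_N(s):=\sup_{F\in\mathcal B}\min_{c\in\R}\|e^y(F-c)^2\|_s,\qquad
\tau(s):=\log\frac{\sigma_D(s)}{\sigma_N(s)} .
\]
Since $F(y)^2\le|y|$, the triangle inequality shows that the minimizing $c$ satisfies $|c|\le C$.

\begin{lemma}\label{lem-tau}
The functions $\sigma_D$, $\sigma_N$ and $\tau$ are continuous and positive on $[1,\infty]$. Moreover $\sigma_D(1)=4/j_0^2$ and $\sigma_N(1)=4/j_1^2$, so that $\tau(1)=4\kappa$.
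\end{lemma}

\begin{proof}
The set $\mathcal B$ is compact for locally uniform convergence, and $\|e^y(F-c)^2\|_s$ is jointly continuous in $(F,c,s)$. So both suprema are attained and are continuous in $s$. Clearly $0<\sigma_N\le\sigma_D$.

Suppose that $\sigma_N(s)=\sigma_D(s)$, and let $F$ attain $\sigma_N(s)$. Then $F$ attains $\sigma_D(s)$ as well, and $c=0$ is a minimizer for $F$. We have $|F(y)|\le\int_y^0|F'|$, and the function on the right belongs to $\mathcal B$. If $s<\infty$, maximality forces equality everywhere, so $F$ has one sign. If $s=\infty$, then $\sigma_D=1/e$ and the maximizers are $\pm\min(|y|,1)$, which also have one sign. In either case, subtracting a small constant of that sign lowers the norm. This is a contradiction, so $\tau(s)>0$.

For $s=1$, the substitution $\rho=2e^{y/2}$ identifies $1/\sigma_D$ and $1/\sigma_N$ with the first positive radial Dirichlet and Neumann eigenvalues of a disc of radius $2$.
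\end{proof}

\begin{lemma}\label{lem-S}
As $\theta\to0$, uniformly in $1\le s\le\infty$,
\[
S(\theta,s)=\big(1+\mathcal O(\sqrt\theta)\big)\,\theta^{-1-1/s}\sigma_D(s).
\]
\end{lemma}

\begin{proof}
Extend $F\in\mathcal B$ by zero and put $f(t)=\theta^{-1/2}F(\theta t+\sqrt\theta)$. Then
\[
h_\R[f]\le1+e^{-2/\sqrt\theta},\qquad \|e^{\theta t}f^2\|_s=e^{-\sqrt\theta}\,\theta^{-1-1/s}\|e^yF^2\|_s,
\]
which gives the lower bound. Conversely, let $h_\R[f]=1$. Write $f=(f-f(0))+f(0)$ for $t<0$, and use \eqref{point} for $t\ge0$. This gives
\[
\|e^{\theta t/2}f\|_{2s}\le\big(\theta^{-1-1/s}\sigma_D(s)\big)^{1/2}+C\theta^{-1/(2s)}. \qedhere
\]
\end{proof}

\section{The estimate on a single cell}\label{sec-cell}

In Sections \ref{sec-cell}--\ref{sec-general} we fix $\eps>0$ and work under the hypothesis
\begin{equation}\label{hyp}
\theta\log p\le\tau(p')-\eps,\qquad\theta\le\theta_0(\eps),
\end{equation}
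where $\theta_0(\eps)\le1/2$ is sufficiently small and depends on $\eps$ only.

To leave room for nonradial states later, we charge large values of the potential at a reduced rate. For $0<a\le\infty$, put
\[
\Psi_a(w):=\begin{cases}w^p&w\le a,\\ (w/4)^p&w>a.\end{cases}
\]
Let $a_0:=1/5$ if $d\ge3$ and $a_0:=\infty$ if $d=2$, and let $a_1:=a_0/256$.

A Neumann condition at a finite point lowers the first eigenvalue. The next proposition shows that the constant $S^p$ remains valid nonetheless, provided that the potential is strong enough to make the second eigenvalue nonpositive.

\begin{proposition}\label{prop-cell}
Assume \eqref{hyp}. Let $J=(-\infty,T)$ with $T\le\infty$, and let $w\ge0$ be such that $e^{-2t}w$ is bounded and vanishes for large $t$. Let $-\mu<0$ be the lowest eigenvalue of $Q_J$. If $T<\infty$, suppose also that there is a function $\varphi$ with
\begin{equation}\label{second}
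\int_J\varphi'^2\,dt=1\le\int_Jw\,(\varphi-c)^2\,dt\qquad\text{for all }c\in\R .
\end{equation}
Then
\[
\mu^\gamma\le S^p\int_J\Psi_{a_1}(w)\,e^{-2\gamma t}\,dt .
\]
\end{proposition}

\begin{proof}
A translation in $t$ multiplies both sides by the same factor, so we may take $\mu=1$. Suppose the inequality fails. Write $w=w_1+w_2$, where $w_2=w\,1_{\{w>a_1\}}$, and put $v_i=Se^{-\theta t}w_i$ and $v=v_1+v_2$. Our assumption is then
\begin{equation}\label{contra}
\|v_1\|_p^p+4^{-p}\|v_2\|_p^p<1 .
\end{equation}
In particular $\|v\|_p\le4$. By Lemma \ref{lem-S}, we have $S^{-1}\le C\theta^{1+1/p'}\le C\theta$.

We first record that $w_2$ has little effect:
\begin{equation}\label{large}
\int_Jw_2F\,dt\le(C\theta^{2/3})^p\,\|v_2\|_p^p
\qquad\text{whenever}\quad 0\le F\le C^p\theta^{-1}e^{-2\gamma t}.
\end{equation}
Indeed, $w_2=0$ if $d=2$. If $d\ge3$, then
\[
w_2\le a_1^{1-p}w_2^p\le C^p\theta^{2p-1}e^{2\gamma t}v_2^p,
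\]
and $2p-2\ge2p/3$ because $p\ge3/2$.

Put $b_0:=\log p+\theta^{-1/2}$. By \eqref{hyp},
\begin{equation}\label{b0}
\theta b_0\le\tau(p')-\eps+\sqrt\theta\le C .
\end{equation}

\emph{Step 1: decay of the ground state when $T>b_0$.}
Let $f$ be the ground state, normalized by $h_J[f]=\int_Jwf^2=1$. H\"older's inequality gives
\begin{equation}\label{small}
\int_0^Twe^{-t}dt\le CS^{-1}\le C\theta .
\end{equation}
Let $\xi(t)=\big(\exp(\frac12e^{\min(t,n)})-e^{1/2}\big)_+$. This function vanishes for $t\le0$ and satisfies $\xi'^2\le\frac12e^{2t}(\xi^2+e)$. Testing the eigenvalue equation with $\xi^2f$, and using \eqref{point} and \eqref{small}, we get
\[
h_J[\xi f]=\int_Jw\,\xi^2f^2+\int_J\xi'^2f^2\le\Big(C\theta+\frac12\Big)h_J[\xi f]+\frac e2 .
\]
Hence $h_J[\xi f]\le C$. Applying \eqref{point} to $f$ and to $\xi f$, and letting $n\to\infty$, we obtain
\begin{equation}\label{decay}
f(t)^2\le Ce^{-t}\exp(-e^t),\qquad0\le t<T .
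\end{equation}
Since $2\gamma t-e^t\le p\,\theta\log p\le Cp$, the bounds \eqref{point} and \eqref{decay} show that \eqref{large} applies to $F=f^2$. For small $\theta$ it gives
\begin{equation}\label{w2f}
\int_Jw_2f^2\,dt\le\frac1{2p}\,4^{-p}\|v_2\|_p^p .
\end{equation}

\emph{Step 2: decay of the potential when $T>b_0$.}
If $T<\infty$, extend $f$ linearly to zero on $[T,T+e^{-T}]$. By \eqref{decay}, the extension satisfies $h_\R[f]\le1+C\exp(-e^T)$. Therefore
\[
\|e^{\theta t}f^2\|_{L^{p'}(J)}\le S\big(1+C\exp(-e^T)\big).
\]
For $b_0\le b\le T$, put
\[
X:=\|v_11_{\{t>b\}}\|_p^p+4^{-p}\|v_2\|_p^p .
\]
By \eqref{contra}, we have $\|v_11_{\{t<b\}}\|_p<(1-X)^{1/p}\le1-X/p$.

We now split $\int_Jwf^2$ into three parts. For $w_1$ on $t<b$ we use H\"older's inequality, for $w_1$ on $t>b$ we use \eqref{small} and \eqref{decay}, and for $w_2$ we use \eqref{w2f}. The result is
\[
1=\int_Jwf^2\,dt<1-\frac Xp+C\exp(-e^b)+\frac X{2p}.
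\]
If $T=\infty$, we may take $b=\infty$, and this is a contradiction. So $T<\infty$, and $X\le Cp\exp(-e^b)$. Taking $p$-th roots, we get
\begin{equation}\label{tail}
\|v\,1_{\{t>b\}}\|_p\le C\exp(-e^b/p),\qquad b_0\le b\le T .
\end{equation}

\emph{Step 3: the potential is too weak for \eqref{second}.}
We may now assume $T<\infty$. Put $T':=\min(T,b_0)$. The function $F(y)=\sqrt\theta\,\big(\varphi(T'+y/\theta)-\varphi(T')\big)$ belongs to $\mathcal B$. By the definition of $\sigma_N$, there is a number $c$ with $|c-\varphi(T')|\le C\theta^{-1/2}$ and
\[
\|e^{\theta t}(\varphi-c)^2\|_{L^{p'}(-\infty,T')}\le e^{\theta T'}\theta^{-1-1/p'}\sigma_N(p').
\]
H\"older's inequality, Lemma \ref{lem-S} and \eqref{b0} now give
\[
\int_{-\infty}^{T'}w_1(\varphi-c)^2dt\le(1+C\sqrt\theta)\,e^{\theta b_0-\tau(p')}\le(1+C\sqrt\theta)\,e^{-\eps}.
\]
On all of $J$ we have $(\varphi(t)-c)^2\le C(\theta^{-1}+|t-T'|)$. So \eqref{large} and \eqref{b0} give
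\[
\int_{-\infty}^{T'}w_2(\varphi-c)^2dt\le(C\theta^{2/3})^p .
\]
Finally, if $T>b_0$, we apply \eqref{tail} on unit intervals and find
\[
\int_{b_0}^Tw\,(\varphi-c)^2dt\le C\sum_{n=0}^\infty(1+n)\,e^n\exp\big(-e^{\,n+\theta^{-1/2}}\big).
\]
The sum of these three bounds is less than $1$ if $\theta_0(\eps)$ is small. This contradicts \eqref{second}.
\end{proof}

\section{Radial potentials}\label{sec-radial}

Neumann bracketing on intervals adapted to the potential was used for Lieb--Thirring inequalities by Weidl \cite{W}, and then in \cite{EF2}. Here we choose the intervals by means of the solution at energy zero. With this choice nothing is lost in the constant.

Let $w=w(t)\ge0$ be bounded with compact support. Let $\varphi$ solve $-\varphi''=w\varphi$, with $\varphi=1$ near $-\infty$. It has finitely many zeros $z_1<\dots<z_N$. If there are none, then $Q_\R\ge0$. Otherwise, choose $T_n\in(z_n,z_{n+1})$ with $\varphi'(T_n)=0$, and put $T_0=-\infty$ and $T_N=\infty$. We call the intervals $J=(T_{n-1},T_n)$ \emph{cells}.

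Each cell contains exactly one zero $z$ of $\varphi$. The substitution $f=\varphi g$ on either side of $z$ shows that
\begin{equation}\label{node}
Q_J[f]\ge0\qquad\text{whenever } f(z)=0 .
\end{equation}
Thus $Q_J$ has at most one negative eigenvalue. We denote it by $-\mu_J$, and put $\mu_J=0$ if there is none.

\begin{proposition}\label{prop-radial}
Assume \eqref{hyp}. For every cell $J$,
\[
\mu_J^\gamma\le S^p\int_J\Psi_{a_0}(w)\,e^{-2\gamma t}dt .
\]
Consequently, the negative eigenvalues $-\la_n$ of $Q_\R$ satisfy
\[
\sum_n\la_n^\gamma\le S^p\int_\R\Psi_{a_0}(w)\,e^{-2\gamma t}dt .
\]
\end{proposition}

\begin{proof}
The second assertion follows from the first by Neumann bracketing. Let $J=(T_{n-1},T_n)$. If $T_n<\infty$, then $\int_Jw\varphi=0$ and $\int_Jw\varphi^2=\int_J\varphi'^2$. Hence
\begin{equation}\label{second2}
0<\int_J\varphi'^2\le\int_Jw\,(\varphi-c)^2\qquad\text{for all }c\in\R .
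\end{equation}
We move the left endpoint of $J$ to $-\infty$ by the change of variables
\[
e^{2\tilde t}=e^{2t}-e^{2T_{n-1}},\qquad k:=e^{2\tilde t-2t}\le1,\qquad\tilde w:=kw .
\]
Then $dt=k\,d\tilde t$. The integrals $\int e^{2t}f^2$ and $\int wf^2$ are unchanged, while $\int f'^2$ does not increase. So the lowest eigenvalue does not increase, and \eqref{second2} is preserved. Proposition \ref{prop-cell} therefore gives
\[
\mu_J^\gamma\le S^p\int\Psi_{a_1}(\tilde w)\,e^{-2\gamma\tilde t}d\tilde t .
\]

It remains to check that $\Psi_{a_1}(\tilde w)e^{-2\gamma\tilde t}d\tilde t\le\Psi_{a_0}(w)e^{-2\gamma t}dt$. We have
\[
\tilde w^pe^{-2\gamma\tilde t}d\tilde t=k^{d/2-1}\,w^pe^{-2\gamma t}dt .
\]
This is enough, except where $w>a_0$ and $\tilde w\le a_1$. At such points $d\ge3$ and $k\le1/256$. Since $\theta\le1/2$, we have $p\le2d/3$, so that $d/2-1\ge d/6\ge p/4$. Hence $k^{d/2-1}\le4^{-p}$, as required.
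\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-plane} (1)]
Let $d=2$. For small $\gamma$, hypothesis \eqref{hyp} holds with $\eps=\frac12\min\tau$. In the sector of angular momentum $m\in\mathbb Z$, the form is $Q_\R[f]+m^2\int f^2dt$. We bracket all sectors with the same cells.

Fix a cell $J$, and define $k\ge0$ by
\[
-k^2=\inf\Big\{Q_J[f]\ \Big|\ \int_Jf^2\,dt=1\Big\}.
\]
Each sector has at most one negative eigenvalue on $J$, of modulus at most $\mu_J$, and it has none if $|m|\ge k$. If $k\le1$, only $m=0$ contributes and Proposition \ref{prop-radial} applies. If $k>1$, the cell contributes at most $3k\mu_J^\gamma$. Since $S^p\to\infty$ as $\gamma\to0$, it suffices to prove that in this case
\begin{equation}\label{heavy}
k\,\mu_J^\gamma\le C\int_Jw^pe^{-2\gamma t}dt .
\end{equation}

Take a smooth partition $\chi_1^2+\chi_2^2=1$, with $\chi_1=0$ for $t\ge z$ and $\chi_2=0$ for $t\le z-1$. By \eqref{node} and the IMS localization formula,
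\[
Q_J[f]\ge-(k^2+C)\int_{J\cap\{t>z-1\}}f^2\,dt .
\]
Hence $\mu_J\le Ck^2e^{-2z}$.

Next we bound $M:=\int_Jw$ from below. If $J$ is bounded, then \eqref{second2} with $c=0$ gives $M|J|\ge1$, and the constant test function gives $k^2\ge M/|J|$. Thus $|J|\ge1/k$ in all cases. It follows that
\[
\sup_Jf^2\le\frac2k\int_J\big(f'^2+k^2f^2\big)dt,
\]
and therefore $M\ge k/2$, by the definition of $k$.

Now apply \eqref{node} to the function $\min(|t-z|,8/k)$. This shows that the integral of $w$ over $J\cap\{|t-z|>8/k\}$ is at most $k/4$. The integral over the rest of $J$ is thus at least $k/4$. By H\"older's inequality,
\[
\int_Jw^pe^{-2\gamma t}dt\ge e^{-2\gamma(z+8)}\Big(\frac k4\Big)^{1+\gamma}\Big(\frac k{16}\Big)^{\gamma}\ge C^{-1}k\,\big(k^2e^{-2z}\big)^\gamma .
\]
This proves \eqref{heavy}.
\end{proof}

\section{General potentials}\label{sec-general}

We use two known results. The first is the sharp Sobolev inequality on the sphere \cite{Be,BV}:
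\begin{equation}\label{beckner}
\|f\|_{L^q(d\omega)}^2\le\|f\|_{L^2(d\omega)}^2+\frac{q-2}{d-1}\,\|\nabla_\omega f\|_{L^2(d\omega)}^2 .
\end{equation}
It holds for $2\le q<\infty$ if $d=3$, and for $2\le q\le2(d-1)/(d-3)$ if $d\ge4$. Its use to compare a weak potential on the sphere with a constant one comes from \cite{DEL}.

The second is the bound
\begin{equation}\label{clr}
L_{\gamma,d}\le11\,(2\pi)^{-d}|B^d|,\qquad d\ge3,\quad\gamma\ge0,
\end{equation}
where $B^d$ is the unit ball. For $\gamma=0$ this is proved in \cite{FLS1}, and it passes to $\gamma>0$ by the argument of Aizenman and Lieb \cite{AL}.

\begin{proposition}\label{prop-general}
If $d\ge3$ and \eqref{hyp} holds, then $C_{\gamma,d}=S^p/|\Sph|$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-one}, only the upper bound is needed. In the coordinates \eqref{cyl}, put
\[
a(t):=\|w(t,\cdot)\|_{L^p(d\omega)},\qquad E:=\{t\ |\ a(t)>1/5\}.
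\]
Write $f=\bar f+f_\perp$, where $\bar f(t)$ is the spherical mean of $f$.

Let $q=2p'$. Then $q\le2d/(d-2)\le6$, so \eqref{beckner} applies. For $t\notin E$, H\"older's inequality, \eqref{beckner} and the Poincar\'e inequality on the sphere give
\[
\int wf^2d\omega\le a\,\Big(\bar f^2+\frac{q-1}{d-1}\int|\nabla_\omega f|^2d\omega\Big)\le a\bar f^2+\frac12\int|\nabla_\omega f|^2d\omega .
\]
For $t\in E$ we use instead
\[
\int wf^2d\omega\le2a\bar f^2+2\int wf_\perp^2\,d\omega .
\]
Hence the form in \eqref{cyl} is bounded below by the orthogonal sum
\begin{equation}\label{split}
\int\big(\bar f'^2-(1+1_E)\,a\bar f^2\big)dt
+\iint\Big((\partial_tf_\perp)^2+\frac12|\nabla_\omega f_\perp|^2-2\cdot1_E\,wf_\perp^2\Big)dt\,d\omega .
\end{equation}

By Proposition \ref{prop-radial}, the first term contributes at most
\[
S^p\int_{\R\setminus E}a^pe^{-2\gamma t}dt+2^{-p}S^p\int_Ea^pe^{-2\gamma t}dt
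\]
to the eigenvalue sum.

For the second term, note that the form of $-\Delta$ in these coordinates is
\[
\iint\Big(f_t^2+|\nabla_\omega f|^2+\frac{(d-2)^2}4f^2\Big)dt\,d\omega .
\]
On functions of spherical mean zero, the Poincar\'e inequality bounds this by $d$ times the kinetic part of the second term in \eqref{split}. So that term dominates a restriction of $-\frac1d\Delta-2\cdot1_EV$. Its contribution is therefore at most
\[
2^pd^{d/2}L_{\gamma,d}\,|\Sph|\int_Ea^pe^{-2\gamma t}dt\le C\,2^p\int_Ea^pe^{-2\gamma t}dt .
\]
Here we used \eqref{clr}, $|\Sph|=d\,|B^d|$ and $|B^d|\le(2\pi e/d)^{d/2}$.

By Lemma \ref{lem-S}, we have $2^{-p}S^p+C2^p\le S^p$ when $\theta$ is small. Since $\int_\R a^pe^{-2\gamma t}dt=|\Sph|^{-1}\int V^p\,dx$, the proposition follows.
\end{proof}

\section{The appearance of a second eigenvalue}\label{sec-second}

We now show that the restriction on $\theta\log p$ in \eqref{hyp} is asymptotically sharp. For large $p$, the optimal potential in \eqref{EL} is close to $Ae^{\beta t}$ until $t$ is about $\log p$, and this long tail can bind a second state.

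\begin{proposition}\label{prop-second}
For every $0<\eps\le1$ there is $p_0$ with the following property. If $p\ge p_0$ and $\theta\log p\ge4\kappa+\eps$, then $C_{\gamma,d}>C^{(1)}_{\gamma,d}$.
\end{proposition}

\begin{proof}
It suffices to show that the potential $w$ of Lemma \ref{lem-one} has two negative eigenvalues. By \eqref{point} and \eqref{EL}, the function $f''$ decays exponentially at $-\infty$. Since $f'\in L^2$, we have $f'(-\infty)=0$, and $f(-\infty)$ is finite. Normalize $f(-\infty)=1$, so that $0<f\le1$.

Then $h_\R[f]\le A\int e^{\beta t}f^2$, which gives $A\ge1/S(\beta,1)$. Moreover $f''\ge-Ae^{\beta t}$, so that
\[
f\ge1-\frac{\rho^2}4,\qquad\text{where}\quad\rho(t):=\frac{2\sqrt A}\beta\,e^{\beta t/2}.
\]
Define $t_0<t_1$ by $\rho(t_0)=1$ and $\rho(t_1)^2=j_1^2e^{\eps/4}$. Since $\beta\log p\ge4\kappa+\eps$, we have $t_1-t_0\le C\log p$. Also,
\[
e^{\beta t_1}\le\tfrac14\,\beta^2S(\beta,1)\,j_1^2e^{\eps/4}.
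\]
By Lemmas \ref{lem-tau} and \ref{lem-S}, the right side is at most $e^{4\kappa+\eps/2}$ when $\beta\le\beta_0(\eps)$. In that case
\[
e^{t_1}\le p^{(4\kappa+\eps/2)/(4\kappa+\eps)} .
\]
When $\beta_0\le\beta\le2$, the number $S(\beta,1)$ is bounded in terms of $\eps$ by \eqref{point}, and then so is $e^{t_1}$. In both cases $e^{t_1}=o(p)$ as $p\to\infty$.

The function $K_0(e^t)$ solves \eqref{EL} with $w=0$. Its Wronskian with $f$ is monotone and vanishes at $+\infty$, and this shows that $f(t)/K_0(e^t)$ is nondecreasing. The function
\[
\sqrt x\,e^xK_0(x)=\int_0^\infty e^{-u}\big(u(2+u/x)\big)^{-1/2}du
\]
is increasing too. Therefore
\[
f(t_1)\ge\tfrac34\exp\big(-e^{t_1}-\tfrac12(t_1-t_0)\big)=e^{-o(p)} .
\]
Since $f$ is nonincreasing, for large $p$ we get $w\ge Ae^{-\eps/8}e^{\beta t}$ on $(-\infty,t_1)$.

On this interval, the Neumann problem $-F''=\nu e^{\beta t}F$ has the eigenvalues $\nu=0$ and $\nu=Ae^{-\eps/4}$. The eigenfunctions are $1$ and $J_0(e^{-\eps/8}\rho)$. So $Q_{(-\infty,t_1)}$ is negative definite on their span. Extending these two functions linearly to zero over a sufficiently long interval, we obtain a two-dimensional space on which $Q_\R$ is negative definite.
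\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Suppose $\gamma\le c\,d/\log d$ with $c\le1/2$. Then $p\le d$, and so
\[
\theta\le\frac{4c}{\log d},\qquad\theta\log p\le4c .
\]
If $c$ is small, \eqref{hyp} therefore holds for all $d\ge3$, with $\eps=\frac12\min\tau$. If $c=\kappa-\eps$, it holds for large $d$, because $1\le p'\le d/(d-2)$ and $\tau$ is continuous with $\tau(1)=4\kappa$. Proposition \ref{prop-general} and Lemma \ref{lem-one} give (1) and the first half of (3).

The quantity $\theta\log p=\frac{4\gamma}{d+2\gamma}\log(\gamma+d/2)$ increases with $\gamma$. At $\gamma=(\kappa+\eps)d/\log d$, it tends to $4\kappa+4\eps$ as $d\to\infty$. So Proposition \ref{prop-second} gives the second half of (3), and hence (2) for all but finitely many $d$. In each remaining dimension, both $p$ and $\theta\log p$ tend to infinity with $\gamma$. Assertion (2) then follows by enlarging $c_2$.
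\end{proof}

\section{The endpoint constants on the half-line}\label{sec-half}

\begin{proof}[Proof of Theorem \ref{thm-half}]
The kernel of $(H_1+\la)^{-1}$ is symmetric, and for $r\le s$ it is given by
\[
G_\la(r,s)=\sqrt{rs}\,I_0(\sqrt\la\,r)\,K_0(\sqrt\la\,s).
\]
Put $g_\la(r):=G_\la(r,r)$ and $y_\la(r):=\frac12\log(I_0/K_0)(\sqrt\la\,r)$. The Wronskian relation for $I_0$ and $K_0$ gives $y_\la'=1/(2g_\la)>0$. Hence
\[
\frac{G_\la(r,s)}{\sqrt{g_\la(r)g_\la(s)}}=e^{-|y_\la(r)-y_\la(s)|}.
\]
As the diagonal of a resolvent, $g_\la(r)$ decreases with $\la$. So for $\la'>\la$, the function $u:=y_{\la'}-y_\la$ is nondecreasing, and
\[
e^{-|y_{\la'}(r)-y_{\la'}(s)|}=e^{-|u(r)-u(s)|}\,e^{-|y_\la(r)-y_\la(s)|}.
\]
The first factor on the right is a positive semidefinite kernel, because $e^{-|x|}$ has a positive Fourier transform.

By the Birman--Schwinger principle, Lemma \ref{lem-trace} now applies to the kernels $G_\la$, the measure $V\,dr$ and the negative eigenvalues $-\la_n$ of $H_1-V$. With $\gamma=(1-\alpha)/2$, we have
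\[
\sup_{\la>0}\la^\gamma g_\la(r)=r^\alpha\sup_{x>0}x^{1-\alpha}I_0(x)K_0(x).
\]
This proves the upper bound for $C_\alpha$.

The lower bound comes from a delta potential, as in \cite{EF2}. Fix $x>0$ and $\delta>0$, and take $V=(1+\delta)\,g_1(x)^{-1}\,n\,1_{[x,x+1/n]}$. As $n\to\infty$, the norm of $\sqrt V\,G_1\sqrt V$ tends to $1+\delta$, so $H_1-V$ has an eigenvalue below $-1$ for large $n$. At the same time,
\[
\int_0^\infty Vr^\alpha dr\to\frac{1+\delta}{x^{1-\alpha}I_0(x)K_0(x)}. \qedhere
\]
\end{proof}

\section{Arbitrary potentials in the plane}\label{sec-plane}

In the plane, the resolvent kernel is infinite on the diagonal. We regularize it at a length that depends on the local size of $V$. The splitting used to control the error is of the type introduced by Cwikel \cite{Cw}; see \cite{HKRV} for the multiplier bound.

\begin{proof}[Proof of Theorem \ref{thm-plane} (2)]
On $\R^2\times(0,\infty)$, put $D:=|x-y|^2+\ell^2+\ell'^2$ and
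\[
k_\la\big((x,\ell),(y,\ell')\big):=\frac1{2\pi}K_0(\sqrt{\la D})=\int_0^\infty e^{-\la t-D/4t}\,\frac{dt}{4\pi t}.
\]
The kernels $e^{-uD}$, $u\ge0$, are positive semidefinite, and hence so is $k_\la$.

Let $\la'>\la$. As a function of $D$, the quotient $K_0(\sqrt{\la'D})/K_0(\sqrt{\la D})$ is the Laplace transform of a probability measure on $[0,\infty)$. This measure is the law of the time that planar Brownian motion with generator $\Delta$ takes to pass from radius $\sqrt{\la'}$ to radius $\sqrt\la$ \cite{Ke}. Thus $k_{\la'}/k_\la$ is positive semidefinite, and the family $k_\la$ satisfies the hypothesis of Lemma \ref{lem-trace}.

Where $V>0$, put $\ell(x):=\gamma\,V(x)^{-1/2}$. Let $\langle\xi\rangle:=(|\xi|^2+\la)^{1/2}$ and
\[
\phi(u):=uK_1(u)=\int_0^\infty e^{-z-u^2/4z}\,dz .
\]
Write $\sqrt V(-\Delta+\la)^{-1/2}=T_1+T_2$, where $T_1$ and $T_2$ have the symbols
\[
\frac{\sqrt{V(x)}}{\langle\xi\rangle}\,\phi\big(\ell(x)\langle\xi\rangle\big)
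\qquad\text{and}\qquad
\gamma\,1_{\{V>0\}}\,m\big(\ell(x)\langle\xi\rangle\big),\quad m(u):=\frac{1-\phi(u)}u .
\]
The function $s\mapsto m(e^s)$ belongs to $H^1(\R)$, so $m(u)=\int u^{i\sigma}\hat m(\sigma)\,d\sigma$ with $\hat m\in L^1(\R)$. The multipliers $\ell(x)^{i\sigma}$ and $\langle\xi\rangle^{i\sigma}$ have modulus one. It follows that $\|T_2\|\le C\gamma$.

For $T_1$, we apply the Cauchy--Schwarz inequality with respect to $e^{-z}dz$ and then substitute $z=t\langle\xi\rangle^2$. This gives
\[
\|T_1^*\eta\|^2\le\int_0^\infty\!\!\int_{\R^2}e^{-t\langle\xi\rangle^2}\Big|\int e^{-ix\cdot\xi}\,e^{-\ell(x)^2/4t}\sqrt{V(x)}\,\eta(x)\,dx\Big|^2\frac{d\xi\,dt}{(2\pi)^2}
=\langle\eta,B_\la\eta\rangle,
\]
where $B_\la$ has the kernel $\sqrt{V(x)}\,k_\la\big((x,\ell(x)),(y,\ell(y))\big)\sqrt{V(y)}$.

Let $-\la_n$ be the $n$-th eigenvalue of $-\Delta-V$. At $\la=\la_n$, the $n$-th singular value of $T_1+T_2$ equals $1$. Hence the $n$-th eigenvalue of $B_{\la_n}$ is at least $(1-C\gamma)^2$. We apply Lemma \ref{lem-trace} to the image of the measure $(1-C\gamma)^{-2}V\,dx$ under $x\mapsto(x,\ell(x))$, and obtain
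\[
\sum_n\la_n^\gamma\le\frac{(2\gamma^2)^{-\gamma}}{2\pi(1-C\gamma)^2}\;\sup_{u>0}u^{2\gamma}K_0(u)\int V^{1+\gamma}dx .
\]
Since $K_0(u)\le1+\log(1/u)$ for $u\le1$, the supremum is at most $e^{2\gamma}/(2e\gamma)$ when $\gamma$ is small. This gives the stated upper bound for $L_{\gamma,2}$.

For the lower bound on $L^{(1)}_{\gamma,2}$, put $R=e^{1/(2\gamma)}$ and take
\[
V=4\gamma(1+\gamma)\,1_{\{|x|<1\}},\qquad\psi=\min\big(1,\,2\gamma\log_+(R/|x|)\big).
\]
Then $\int(V\psi^2-|\nabla\psi|^2)=4\pi\gamma^2$ and $\|\psi\|^2\le\pi R^2$. Hence $\la_1^\gamma\ge(4\gamma^2)^\gamma/e$. Dividing by $\int V^{1+\gamma}=\pi(4\gamma(1+\gamma))^{1+\gamma}$ gives the result.
\end{proof}

\appendix

\section{A trace bound for families of kernels}\label{sec-appendix}

The following lemma adapts the monotonicity argument of \cite{HLT}, in the form given in \cite{HLW}. Those papers treat the free resolvent on the line, whose diagonal is constant. The additional step here is to divide by the diagonal first, so that monotonicity is required only of the normalized kernels.

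\begin{lemma}\label{lem-trace}
Let $m$ be a finite measure with compact support $Y$ in a Euclidean space. For $\la>0$, let $k_\la$ be a real, continuous, positive semidefinite kernel on $Y$ with positive diagonal, and put
\[
\widehat k_\la(x,y):=\frac{k_\la(x,y)}{\sqrt{k_\la(x,x)\,k_\la(y,y)}}.
\]
Suppose that whenever $\la'>\la$, the kernel $\widehat k_{\la'}$ is the pointwise product of $\widehat k_\la$ and a real, continuous, positive semidefinite kernel. Let $c$ be a continuous function with $\la^\gamma k_\la(y,y)\le c(y)$ for all $\la$ and $y$.

Let $\la_1\ge\dots\ge\la_N>0$, and suppose that for each $n$ the $n$-th largest eigenvalue of $k_{\la_n}$ on $L^2(m)$ is at least $1$. Then
\[
\sum_{n=1}^N\la_n^\gamma\le\int_Yc\,dm .
\]
\end{lemma}

\begin{proof}
Let $A_\la$ be the operator on $L^2(m)$ with kernel $\sqrt{c(x)}\,\widehat k_\la(x,y)\sqrt{c(y)}$. It is nonnegative, and $\Tr A_\la=\int c\,dm$. Let $\Sigma_n(\la)$ be the sum of its $n$ largest eigenvalues.

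We claim that $\Sigma_n$ is nonincreasing. Let $\la'>\la$. The kernel relating $\widehat k_{\la'}$ to $\widehat k_\la$ equals $1$ on the diagonal. By Mercer's theorem it has the form $\sum_i\chi_i(x)\chi_i(y)$ with $\sum_i\chi_i^2=1$, so that $A_{\la'}=\sum_i\chi_iA_\la\chi_i$. If $P$ is an orthogonal projection of rank $n$, then $P':=\sum_i\chi_iP\chi_i$ satisfies $0\le P'\le1$ and $\Tr P'=n$. Hence
\[
\Tr(PA_{\la'})=\Tr(P'A_\la)\le\Sigma_n(\la),
\]
which proves the claim.

Next, $\la^\gamma k_\la=DA_\la D$, where $D$ is multiplication by a function with values in $[0,1]$. So the $n$-th eigenvalue of $A_{\la_n}$ is at least $\la_n^\gamma$. In particular $\Sigma_1(\la_1)\ge\la_1^\gamma$, and for $n\ge2$,
\[
\Sigma_n(\la_n)\ge\Sigma_{n-1}(\la_n)+\la_n^\gamma\ge\Sigma_{n-1}(\la_{n-1})+\la_n^\gamma .
\]
By induction, $\sum_{n=1}^N\la_n^\gamma\le\Sigma_N(\la_N)\le\Tr A_{\la_N}$.
\end{proof}

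\end{document}
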